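\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\im}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Err}{\mathcal O}
\newcommand{\NA}{\mathcal N_A}
\newcommand{\NB}{\mathcal N_B}
\newcommand{\Lsqr}{\mathsf L_2}
\newcommand{\Sob}{\mathsf H}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title[Periodic waveguides with infinitely many gaps]{Infinitely many
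spectral gaps for the Laplacian on smooth periodic waveguides and
branched domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Periodic quantum graphs often have infinitely many spectral gaps, but
  thin-network approximations transfer only finitely many of them to a
  network of any fixed width. We construct a planar junction which
  transmits weakly at all high energies, and prove that the Dirichlet and
  Neumann Laplacians on networks built with it can have spectra of
  arbitrarily small upper density. In particular, the Bethe--Sommerfeld
  property fails for a simply connected periodic waveguide with smooth
  boundary, and for the plane with a doubly periodic array of smooth
  obstacles. The effect is purely geometric.
\end{abstract}

\maketitle

%----------------------------------------------------------------------
\section{Introduction}
%----------------------------------------------------------------------

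A quantum graph is meant to describe waves in a network of narrow channels,
and one would like to know which of its properties belong to the network and
which are artefacts of the idealisation. The usual approach is to let the
width tend to zero. Neumann networks then converge to graphs with Kirchhoff
coupling \cite{KZ01,EP05,Po06}, while in the Dirichlet case the limit is
governed by scattering at the junctions \cite{MV07,Gr08}. Exner and
Post~\cite{EP13} showed that, once scaled electric and magnetic potentials
are admitted, every self-adjoint vertex coupling arises as a norm-resolvent
limit. For recent estimates on periodic thin structures we refer
to~\cite{CW26}.

Some of the most characteristic properties of graphs, however, concern
\emph{high} energies. A periodic graph commonly has infinitely many spectral
gaps \cite{BB13,ET17}, and with couplings of $\delta'$ type the gaps even
dominate the bands \cite{AEL94}. Norm-resolvent convergence cannot detect
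this: for a given width it controls only a bounded part of the spectrum.
Accordingly, the known constructions yield any prescribed \emph{finite}
number of gaps, be it for periodic waveguides \cite{Yo98,FS08,Na10},
periodic domains \cite{Kh14}, or covering manifolds \cite{Po03,EP05,ST16}.
Infinitely many gaps have been obtained for periodic systems of surfaces
which communicate through points or line segments \cite{BEG03}.

There is a good reason to expect that a positive width destroys the effect.
A planar channel carries a number of modes proportional to $\sqrt\lambda$ at
energy $\lambda$, and a gap requires all of them to be blocked at once. For
periodic Schr\"odinger operators in $\R^d$, $d\ge2$, the number of gaps is
indeed finite; this is the Bethe--Sommerfeld conjecture, proved for smooth
potentials and all lattices in \cite{Pa08}, see also \cite{PS10,Ku16}.
Results of the same type hold in a straight strip when the period is small
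\cite{Bo19}. To our knowledge it has remained open whether the Laplacian on
a periodic waveguide, or on a periodically perforated plane, can have
infinitely many gaps.

Here we show that it can, even if the boundary is smooth, and that the gaps
may fill as large a proportion of the energy axis as we wish. We insert into
each edge of a network a junction which we call a \emph{valve}. It has
openings of a small but fixed size $w$. For both the Dirichlet and the
Neumann Laplacian $H_\Omega$ on the resulting domain we prove that
\begin{equation*}
  \limsup_{\Lambda\to\infty}
  \frac{|\sigma(H_\Omega)\cap[0,\Lambda]|}{\Lambda}\le cNw^{\gamma},
\end{equation*}
where $|\cdot|$ is the Lebesgue measure, $c$ and $\gamma$ are positive
absolute constants, and $N$ is a combinatorial quantity equal to $2$ for a
simple waveguide. The bound does not depend on the shape of the network
between the valves. Periodicity is not needed either, as long as only
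finitely many shapes occur. The argument runs as follows:
\begin{enumerate}
\item The valve is half of an ellipse, with one window between the foci and
  another outside them. Each eigenfunction of the closed valve is
  classically forbidden at one of the two windows.
\item We remove the Cauchy data of each eigenfunction at its forbidden
  window by a correction concentrated in a Fresnel zone.
\item Using these corrections we split every solution of frequency $k$ into
  two parts, each attached to one window only. The parts interact through an
  operator of trace norm $\Err(w^\gamma k)$. Thus the valve behaves like a
  weak coupling of few channels, although its windows carry about $wk$
  modes.
\item Such an interaction can spread the eigenvalues of the separated pieces
  only over a small fraction of the interval $[k^2,(k+1)^2]$.
\end{enumerate}

The geometric idea in the first step is old. It underlies the unilluminable
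room of L.~and R.~Penrose \cite{PP58,Ra78} and the trapping obstacle of
Livshits, see \cite{Me95}. It does not by itself produce gaps, because waves
are diffracted from one family of rays into the other, and an uncontrolled
leak of even one channel could close them all. The new point is the estimate
of this leak, uniformly in the energy and in whatever lies behind the
windows. We also use Gaussian beams, the Birman--Schwinger principle, and
finite propagation speed in the manner of \cite{CGT82}.

Section~\ref{sec:valve} describes the valve. In Section~\ref{sec:net} we
define the networks and construct the corrections.
Section~\ref{sec:dec} contains the splitting and the main result,
Theorem~\ref{thm:main}. Periodic domains are treated in
Section~\ref{sec:ex}, where a different and simpler argument also gives
periodic manifolds without boundary having infinitely many gaps, in every
dimension greater than two.

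%----------------------------------------------------------------------
\section{The junction on the level of rays and modes}
\label{sec:valve}
%----------------------------------------------------------------------

We fix one of the two boundary conditions for the whole argument, and put
\begin{equation*}
  \iota=1,\quad\gamma=\tfrac14\quad\text{(Dirichlet)},\qquad\qquad
  \iota=0,\quad\gamma=\tfrac1{24}\quad\text{(Neumann)}.
\end{equation*}
The symbol $\lesssim$ denotes an inequality up to an absolute constant. Such
constants never depend on $w$.

Identifying $\R^2$ with $\C$, we define the valve as
\begin{equation*}
  E:=\{\cosh(\mu+\im\nu)\,:\,0<\mu<1,\ 0<\nu<\pi\},
\end{equation*}
the upper half of an ellipse with foci $\pm1$. In the conformal coordinates
$(\mu,\nu)$ the area element is $(\sinh^2\mu+\sin^2\nu)\dd\mu\dd\nu$. For
$0<w\le2^{-18}$ the two \emph{windows} are the subsets
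\begin{equation*}
  A:=\{\cos\nu\,:\,|\nu-\pi/2|<w\},\qquad
  B:=\{\pm\cosh\mu\,:\,1-w<\mu<1\}
\end{equation*}
of the base of $E$. Their distance exceeds one. The window $B$ has two
components, adjacent to the two corners of $E$; this will allow us to build
networks without corners, see Figure~\ref{fig:guide}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.05]
  \clip (-2.1,-1.2) rectangle (10.1,1.4);
  \foreach \x in {-4,0,4,8}{
    \begin{scope}[shift={(\x,0)}]
      \draw[thick] (1.54,0) arc (0:180:1.54 and 1.18);
      \draw[thick] (-1.54,0) to[out=-90,in=180] (-1.44,-0.15)
        to[out=0,in=180] (-1.2,0) -- (-0.25,0)
        to[out=0,in=90] (-0.1,-0.2) to[out=-90,in=0] (-1.2,-0.6)
        to[out=180,in=-90] (-2.46,0);
      \draw[thick] (0.25,0) -- (1.2,0) to[out=0,in=90] (1.35,-0.2)
        to[out=-90,in=180] (2.8,-1) to[out=0,in=-90] (4.1,-0.2)
        to[out=90,in=180] (4.25,0);
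      \draw[densely dotted] (-1.54,0)--(-1.2,0) (-0.25,0)--(0.25,0)
        (1.2,0)--(1.54,0);
      \fill (-1,0) circle (1.3pt) (1,0) circle (1.3pt);
    \end{scope}}
  \node at (4,0.8) {$E$};
  \node at (4,0.2) {\scriptsize $A$};
  \node at (5.33,0.2) {\scriptsize $B$};
  \node at (2.67,0.2) {\scriptsize $B$};
\end{tikzpicture}
\caption{A periodic waveguide with valves. The windows are dotted and drawn
too wide; the bullets are the foci.}
\label{fig:guide}
\end{figure}

Let $H_E$ be the Laplacian of the \emph{closed} valve, with the chosen
condition on all of $\partial E$.

\begin{lemma}\label{lem:sep}
  There is an orthonormal basis of real eigenfunctions
  $\Phi_n=\varphi_n(\mu)\psi_n(\nu)$ of $H_E$, with eigenvalues
  $\lambda_n=k_n^2$, $k_n\ge0$, such that
  \begin{equation}\label{eq:sep}
    \varphi_n''+(\lambda_n\sinh^2\mu+a_n)\varphi_n=0,\qquad
    \psi_n''+(\lambda_n\sin^2\nu-a_n)\psi_n=0
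  \end{equation}
  for some $a_n\in\R$. Both factors satisfy the chosen condition at their
  endpoints, and $\psi_n$ is even or odd with respect to $\pi/2$.
\end{lemma}

\begin{proof}
  By conformal invariance of the Dirichlet integral, the eigenspace of an
  eigenvalue $\lambda$ is the kernel of $L_1\otimes1+1\otimes L_2$ on the
  coordinate rectangle, where $L_1=-\partial_\mu^2-\lambda\sinh^2\mu$ and
  $L_2=-\partial_\nu^2-\lambda\sin^2\nu$. This kernel is spanned by products
  of eigenfunctions of $L_1$ and $L_2$ with opposite eigenvalues. Those
  eigenvalues are simple, which gives the parity. It also shows that two
  different products are orthogonal in each variable separately, hence also
  with respect to the weight $\sinh^2\mu+\sin^2\nu$.
\end{proof}

We divide the indices into two classes,
\begin{equation*}
  \NA:=\{n:a_n\le0\},\qquad\NB:=\{n:a_n>0\},
\end{equation*}
and call $A$, respectively $B$, the \emph{forbidden window} of $n$.

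\begin{remark}
  A billiard ray in $E$ which meets the base between the foci stays tangent
  to a confocal hyperbola and never reaches $B$. A ray which meets it outside
  the foci stays tangent to a confocal ellipse and never reaches $A$. These
  are the classical counterparts of $\NB$ and $\NA$. The only exception is
  the ray running along the base, which passes both windows and is
  responsible for the leak. This picture will not be used in the proofs.
\end{remark}

%----------------------------------------------------------------------
\section{Laplacians on networks with valves}
\label{sec:net}
%----------------------------------------------------------------------

\subsection{The spaces and operators}\label{sec:spaces}

By a \emph{valve network} with parameter $w$ we mean a domain
$\Omega\subset\R^2$ with $\mathsf C^\infty$ boundary and the following
structure.
\begin{enumerate}
\item It contains copies $E_e$ of $E$, identified with $E$ by fixed
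  isometries and having disjoint closures, such that
  $\Omega\cap\partial E_e=A_e\cup B_e$.
\item The set $\Omega\setminus\bigcup_e\overline{E_e}$ is a disjoint union
  of bounded open sets $X_v$, the \emph{chambers}, which need not be
  connected. For each $e$, the window $A_e$ opens into one chamber and the
  window $B_e$ into a different one. Thus chambers and valves are the
  vertices and edges of a graph.
\item Let $\Omega_v$ be the union of $X_v$, the windows opening into it, and
  the adjacent valves. Then $\Omega_v$ is a bounded open set with Lipschitz
  boundary. Up to isometries respecting the identifications of the valves,
  there are only finitely many \emph{types} of sets $\Omega_v$.
\end{enumerate}
We denote by $N$ the sum of the degrees $\deg v$, taken over one vertex of
each type. The Laplacians on $\Omega$ and $\Omega_v$ with the chosen boundary
condition are denoted by $H_\Omega$ and $H_v$. Note that $H_v$ has compact
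resolvent, and that in $\Omega_v$ the far window of each valve is closed.

Since $E$ is convex, $\dom H_E$ consists of the functions in $\Sob^2(E)$
which satisfy the boundary condition \cite[Sec.~3.2]{Gri85}. Let $\mathcal D$
be the larger space of those $u\in\Sob^2(E)$ which satisfy it on
$\partial E\setminus(A\cup B)$. By elliptic regularity, functions in
$\dom H_\Omega$ are locally in $\Sob^2$ up to the boundary, so their
restrictions to the valves belong to $\mathcal D$. We say that $u$ is
\emph{flat} on a window if both $u$ and its normal derivative
$\partial_{\mathrm n}u$ vanish there.

We write $(f,g):=\int_Efg$, without conjugation, and $f\otimes g$ for the
operator $u\mapsto(u,g)f$. For $u,f\in\mathcal D$, Green's formula reads
\begin{equation}\label{eq:green}
  (\Delta u,f)-(u,\Delta f)=[u,f]_A+[u,f]_B,\qquad
  [u,f]_A:=\int_A(f\,\partial_{\mathrm n}u-u\,\partial_{\mathrm n}f),
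\end{equation}
with $[u,f]_B$ defined in the same way.

Fix a smooth function $\chi_0\colon[0,\infty)\to[0,1]$, equal to one on
$[0,1]$ and supported in $[0,2)$. The function
$\chi:=\chi_0(8\mu)\chi_0(8|\nu-\pi/2|)$ is smooth on $\overline E$, equals
one near $A$ and zero near $B$, and has vanishing normal derivative. In
particular, multiplication by $\chi$ is bounded on $\dom H_E$.

\subsection{Estimates at the forbidden window}\label{sec:est}

The two windows can be treated together. In the right half of $E$ we use
coordinates $(s,t)\in[0,\frac14]^2$, namely
\begin{align*}
  &\text{near $A$:}&s&=\pi/2-\nu,&t&=\mu,&U(s)&=\cos^2s,&V(t)&=\sinh^2t,\\
  &\text{near $B$:}&s&=1-\mu,&t&=\nu,&U(s)&=\sinh^2(1-s),&V(t)&=\sin^2t.
\end{align*}
In either patch $\Delta=(U+V)^{-1}(\partial_s^2+\partial_t^2)$, with
$U\gtrsim1$ and $0\le V\le2t^2$. The window consists of the segment
$\{t=0,\ s<w\}$ and its mirror image.

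Let $m_0=m_0(w)\ge1/w$ be a sufficiently large integer. For $k_n\ge m_0$ put
\begin{equation*}
  m:=\lfloor k_n\rfloor,\qquad b_n:=|a_n|/m,\qquad l:=\lfloor b_n\rfloor.
\end{equation*}
A \emph{block} $\mathcal B$ is the set of all $n$ with a given forbidden
window, a given parity, and given values of $m$ and $l$. In this subsection
we fix a block and work in the patch of its forbidden window.

The $s$-dependent factors of the $\Phi_n$, $n\in\mathcal B$, all satisfy the
same condition at $s=0$, either Dirichlet or Neumann. It comes from the
parity near $A$ and from the elliptic arc near $B$. We set $Y:=\sin$ in the
first case and $Y:=\cos$ in the second. Let
\begin{equation*}
  \omega(s):=(m^2U(s)+ml)^{1/2},\qquad\theta(s):=\int_0^s\omega,
\end{equation*}
so that
\begin{equation}\label{eq:omega}
  m\lesssim\omega,\qquad|\omega'|\lesssim\omega,\qquad
  0\le\omega-m\sqrt U\lesssim l.
\end{equation}
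Define $y=y(s;\kappa,b)$ by
\begin{equation*}
  y''+(\kappa^2U+mb)y=0,\qquad y(0)=Y(0),\quad y'(0)=\omega(0)Y'(0).
\end{equation*}
It is an entire function of $(\kappa,b)$, which we consider on the bidisc
\begin{equation*}
  \mathbb D:=\{(\kappa,b)\in\C^2:|\kappa-m|\le2,\ |b-l|\le2\}.
\end{equation*}
By~\eqref{eq:sep} and the sign of $a_n$, for $n\in\mathcal B$ we have
\begin{equation}\label{eq:factor}
  \Phi_n=c_n\,y(s;k_n,b_n)\,z_n(t),\qquad z_n''=(mb_n-\lambda_nV)z_n,
\end{equation}
where $c_n\in\R$ and $z_n(0)=1-\iota$, $z_n'(0)=\iota$.

\begin{lemma}\label{lem:ode}
  For $(\kappa,b)\in\mathbb D$ and $0\le s\le\frac14$ we have
  \begin{equation*}
    |y-Y(\theta)|+|y'/\omega-Y'(\theta)|\lesssim s,\qquad
    |y''+m^2Uy|\lesssim(1+l)m.
  \end{equation*}
  In particular, $|y|\lesssim1$ and $|y'|\lesssim(1+l)m$.
\end{lemma}

\begin{proof}
  We have $|\kappa^2U+mb-\omega^2|\lesssim m$. By~\eqref{eq:omega}, the vector
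  $\xi=(y,y'/\omega)$ therefore solves $\xi'=(\omega J+R)\xi$, where
  $J=\bigl(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr)$ and
  $\norm R\lesssim1$. As $\e^{\theta J}$ is a rotation, Gronwall's inequality
  gives $|\e^{-\theta J}\xi(s)-\xi(0)|\lesssim s$. This is the first estimate,
  and the second follows from the equation.
\end{proof}

The next lemma expresses that the window is forbidden. It is essential that
the whole block is estimated at once.

\begin{lemma}\label{lem:amp}
  We have
  $\sum_{n\in\mathcal B}c_n^2\lesssim\e^{-\sqrt l/4}\,m^{1/2+\iota}$.
\end{lemma}

\begin{proof}
  Integration by parts and~\eqref{eq:omega} give
  $\int_0^{s_0}Y(\theta)^2\dd s=s_0/2+\Err(1/m)$. By Lemma~\ref{lem:ode} we
  can thus fix a small absolute constant $s_0>0$ such that, for $m_0$ large,
  \begin{equation*}
    \int_0^{s_0}y(s;k_n,b_n)Y(\theta(s))\dd s\ge s_0/4,\qquad n\in\mathcal B.
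  \end{equation*}
  Put $t_0:=1/(4\sqrt m)$. On $[0,t_0]$ we have $\lambda_nV\le m/2$, so the
  coefficient in~\eqref{eq:factor} is at least $(l-1)m$. The solution $z_*$
  of $z_*''=(l-1)mz_*$ with the initial data of $z_n$ is positive on
  $(0,t_0]$, and Sturm comparison gives $z_n\ge z_*$ there. Integrating the
  explicit function $z_*$ we find
  \begin{equation*}
    \int_0^{t_0}z_n\dd t\gtrsim\e^{\sqrt l/8}m^{-(1+\iota)/2}.
  \end{equation*}
  Let $\eta:=Y(\theta)/(U+V)$ on $[0,s_0]\times[0,t_0]$ and $\eta:=0$ on the
  rest of $E$. Then $\norm\eta^2\lesssim m^{-1/2}$ and
  $|(\Phi_n,\eta)|\gtrsim|c_n|\e^{\sqrt l/8}m^{-(1+\iota)/2}$. The claim is now
  Bessel's inequality.
\end{proof}

We come to the corrections. This is the only place where we gain from the
smallness of the windows.

\begin{proposition}\label{prp:corr}
  There is an entire map $(\kappa,b)\mapsto\Psi(\kappa,b)\in\dom H_E$, real
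  for real arguments, whose values are supported in the patch and its mirror
  image, such that
  \begin{enumerate}
  \item $\Phi_n-c_n\Psi(k_n,b_n)$ is flat on the forbidden window for all
    $n\in\mathcal B$;
  \item on $\mathbb D$ we have
    \begin{equation}\label{eq:corr}
      \norm{(H_E-m^2)\Psi}+m\norm\Psi\lesssim w^\gamma(1+l)\,m^{3/4-\iota/2}.
    \end{equation}
  \end{enumerate}
\end{proposition}

\begin{proof}
  We construct $\Psi$ as a smooth function on the patch which satisfies at
  $s=0$ the same homogeneous condition as $y$, and the chosen boundary
  condition at $t=0$. Extending it by zero, and then to the left half of $E$
  with the parity of the block, we obtain an element of $\dom H_E$. It
  suffices to estimate $L\Psi$ and $m\Psi$ in $\Lsqr(\dd s\dd t)$, where
  \begin{equation*}
    L:=\partial_s^2+\partial_t^2+m^2(U+V).
  \end{equation*}
  Put $h:=(w/m)^{1/2}$, and recall that $m\ge1/w$.

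  \emph{Dirichlet case.} We take
  \begin{equation*}
    \Psi:=y(s)\chi_0(s/w)\,t\,\chi_0(t/h).
  \end{equation*}
  On the window $\Psi=0$ and $\partial_t\Psi=y$, which gives the first
  assertion. By Lemma~\ref{lem:ode},
  \begin{equation*}
    |L\Psi|+m|\Psi|\lesssim(1+l)mh+\frac{(1+l)mh}w+\frac h{w^2}+\frac1h+m^2h^3
    \lesssim\frac{(1+l)mh}w.
  \end{equation*}
  The support has area at most $4wh$, so the norm is
  $\lesssim(1+l)mh^{3/2}w^{-1/2}=(1+l)(wm)^{1/4}$.

  \emph{Neumann case.} Here a plain cut-off gives no small factor, and we
  begin with a beam focused at the window. Put $\delta:=w^{1/6}$ and
  $\rho:=\delta^3=w^{1/2}$. The function
  \begin{equation*}
    G(S,\tau):=(1+\im S/\rho)^{-1/2}
    \exp\Bigl(-\frac{\tau^2}{2(\rho+\im S)}\Bigr)
  \end{equation*}
  solves $2\im\partial_SG+\partial_\tau^2G=0$, and
  \begin{equation}\label{eq:gauss}
    \int_\R|G|^2\dd\tau=\sqrt{\pi\rho},\qquad
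    \int_\R\tau^4|G|^2\dd\tau
    =\frac34\sqrt{\pi\rho}\,\Bigl(\rho+\frac{S^2}\rho\Bigr)^2.
  \end{equation}
  Set $\theta_0(s):=m\int_0^sU^{1/2}$, $S(s):=\int_0^sU^{-1/2}$,
  $\tau:=\sqrt m\,t$, and
  \begin{equation*}
    g:=\e^{\im\theta_0}G(S,\tau)\,\chi_0(s/\delta)\chi_0(8t).
  \end{equation*}
  Since $\theta_0'^{\,2}=m^2U$ and $\theta_0'S'=m$, the leading terms of $Lg$
  cancel, and
  \begin{equation*}
    Lg=\e^{\im\theta_0}G\,\chi_0(8t)\Bigl((\im\theta_0''+m^2V)\chi_0(s/\delta)
    +\frac{2\im\theta_0'}\delta\chi_0'(s/\delta)\Bigr)+g_1.
  \end{equation*}
  The remainder $g_1$ consists of the term containing
  $\partial_s^2(G\chi_0(s/\delta))$ and of those in which $\chi_0(8t)$ is
  differentiated. For fixed $w$ its norm is bounded uniformly in $m$. We have
  $|\theta_0'|+|\theta_0''|\lesssim m$ and $m^2V\le2m\tau^2$. Hence
  \eqref{eq:gauss} gives, for $m_0$ large,
  \begin{equation}\label{eq:beam}
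    \norm{Lg}+m\norm g\lesssim m^{3/4}\delta^{1/2}\rho^{1/4}
    \Bigl(\frac1\delta+\frac{\delta^2}\rho\Bigr)+\norm{g_1}
    \lesssim m^{3/4}w^{1/24}.
  \end{equation}
  Let $\Psi^{(1)}:=\operatorname{Re}g$ if $Y=\cos$ and
  $\Psi^{(1)}:=\operatorname{Im}g$ if $Y=\sin$. At $s=0$ the function $g$ is
  real and $\partial_sg$ is imaginary, so $\Psi^{(1)}$ satisfies the required
  condition there. Moreover, $\partial_t\Psi^{(1)}=0$ at $t=0$.

  It remains to correct the values on the window. For $s\le2w$ we have
  $g(s,0)=\e^{\im\theta_0}p(s)$, where $|p-1|\lesssim w/\rho$,
  $|p'|\lesssim1/\rho$ and $|p''|\lesssim1/\rho^2$. Furthermore,
  $|\theta-\theta_0|\lesssim lw$ and $|\omega-\theta_0'|\lesssim l$
  by~\eqref{eq:omega}. Lemma~\ref{lem:ode} and the inequality $mw\ge1$ then
  show that $r:=y-\Psi^{(1)}(\cdot,0)$ obeys
  \begin{equation*}
    |r|+\frac{|r'|}m\lesssim\frac{(1+l)w}\rho,\qquad
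    |r''+m^2Ur|\lesssim\frac{(1+l)m}\rho\qquad(s\le2w).
  \end{equation*}
  Consequently $\Psi^{(2)}:=r(s)\chi_0(s/w)\chi_0(t/h)$ satisfies
  $|L\Psi^{(2)}|+m|\Psi^{(2)}|\lesssim(1+l)m/\rho$ on a set of area at most
  $4wh$, which gives a norm $\lesssim(1+l)m^{3/4}w^{1/4}$. The sum
  $\Psi:=\Psi^{(1)}+\Psi^{(2)}$ equals $y$ on the window, and
  \eqref{eq:corr} follows from this estimate and~\eqref{eq:beam}.

  In both cases $\Psi$ depends on $(\kappa,b)$ only through $y$, and does so
  affinely. Hence it is entire, and real for real arguments.
\end{proof}

We put $\Psi_n:=c_n\Psi(k_n,b_n)$ if $n$ belongs to a block. For the finitely
many $n$ with $k_n<m_0$ we put $\Psi_n:=\chi\Phi_n$ if $n\in\NA$, and
$\Psi_n:=(1-\chi)\Phi_n$ if $n\in\NB$. Then, for every $n$,
\begin{equation}\label{eq:flat}
  \begin{gathered}
  \Phi_n-\Psi_n\text{ is flat on the forbidden window of $n$,}\\
  \Psi_n\text{ is flat on the other window.}
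  \end{gathered}
\end{equation}
Lemma~\ref{lem:amp} and~\eqref{eq:corr} also show that the graph norm of
$\Psi_n$ is $\Err(1+k_n^2)$.

%----------------------------------------------------------------------
\section{Decoupling of the operators}
\label{sec:dec}
%----------------------------------------------------------------------

\subsection{Trace class perturbations}

We need two standard facts, and include their short proofs. The trace norm
is denoted by $\norm\cdot_1$.

\begin{lemma}\label{lem:abs}
  \leavevmode
  \begin{enumerate}
  \item\label{abs.i} Let $H$ be self-adjoint and bounded from below, with
    compact resolvent, and let $T\ge0$ be of trace class. Then there is a set
    of measure at most $8\tr T$, containing $\sigma(H)$, such that
    $\norm{T^{1/2}(H-\lambda)^{-1}T^{1/2}}\le\frac14$ for all real $\lambda$
    outside it.
  \item\label{abs.ii} Let $k\mapsto C_k$ be holomorphic in the disc $|k-K|<2$
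    with values in the trace class, and let $\norm{C_k}_1\le\varkappa$. Then
    there is $T\ge0$ with $\tr T\le4\varkappa$ such that, whenever
    $|k-K|\le1$, we have $C_k=T^{1/2}M_kT^{1/2}$ with $\norm{M_k}\le1$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  \eqref{abs.i} Let $\lambda_j(t)$ be the $j$-th eigenvalue of $H+tT$, a
  nondecreasing function of $t$. We take the union of the intervals
  $[\lambda_j(-4),\lambda_j(4)]$. Their total length is at most $8\tr T$ by
  the variational principle for sums of the lowest eigenvalues. If
  $\lambda\notin\sigma(H)$ and the norm in question exceeds $\frac14$, then
  the compact self-adjoint operator $T^{1/2}(H-\lambda)^{-1}T^{1/2}$ has an
  eigenvector $\xi$ with eigenvalue $-1/t$, $|t|<4$. Then
  $(H-\lambda)^{-1}T^{1/2}\xi$ is an eigenvector of $H+tT$ with eigenvalue
  $\lambda$, so $\lambda$ lies in one of the intervals.

  \eqref{abs.ii} Write $C_k=\sum_{p\ge0}(k-K)^pD_p$, where
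  $\norm{D_p}_1\le2^{-p}\varkappa$ by Cauchy's estimate, and put
  $T:=\sum_p(|D_p|+|D_p^*|)$. Polar decomposition and the Cauchy--Schwarz
  inequality give $|\langle C_kf,g\rangle|\le\norm{T^{1/2}f}\,\norm{T^{1/2}g}$
  for $|k-K|\le1$, which is equivalent to the factorisation.
\end{proof}

\subsection{Splitting of solutions in a valve}

Fix a real even function $\zeta$ with $\zeta(0)=1$ whose Fourier transform is
smooth and supported in $[-\frac14,\frac14]$. It is entire and decays faster
than any power in every horizontal strip. Let $K$ be a large integer and
$|k-K|\le2$. We define
\begin{equation*}
  Z_k(\kappa):=\frac{\zeta(\kappa-k)+\zeta(\kappa+k)}{1+\zeta(2k)},
\end{equation*}
an even function of $\kappa$ with $Z_k(\pm k)=1$. Let $\epsilon_n:=-1$ for
$n\in\NA$ and $\epsilon_n:=1$ for $n\in\NB$. The interaction between the two
sides of the valve will be the operator
\begin{equation}\label{eq:C}
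  C_k:=\sum_n\epsilon_nZ_k(k_n)
  \bigl(\Phi_n\otimes\Xi_n-\Xi_n\otimes\Phi_n\bigr),\qquad
  \Xi_n:=(H_E-k^2)\Psi_n.
\end{equation}
By Weyl's law and the decay of $Z_k$, the series converges in trace norm,
uniformly in $|k-K|\le2$. Hence $C_k$ is holomorphic in $k$.

\begin{proposition}\label{prp:trace}
  There is $K_0(w)$ such that $\norm{C_k}_1\lesssim w^\gamma K$ for
  $K\ge K_0(w)$ and $|k-K|\le2$.
\end{proposition}

\begin{proof}
  The two halves of~\eqref{eq:C} are transposes of each other, so it is
  enough to treat the second one. The finitely many terms with $k_n<m_0$ tend
  to zero as $K\to\infty$. On a block $\mathcal B$ the sign $\epsilon_n$ is
  constant, and we have to estimate
  \begin{equation*}
    C_{\mathcal B}:=\sum_{n\in\mathcal B}c_n\,\Gamma(k_n,b_n)\otimes\Phi_n,
    \qquad\Gamma(\kappa,b):=Z_k(\kappa)(H_E-k^2)\Psi(\kappa,b).
  \end{equation*}
  By Cauchy's formula, $C_{\mathcal B}$ is the average, over the torus
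  $|\kappa-m|=|b-l|=2$, of the rank-one operators
  \begin{equation*}
    \Gamma(\kappa,b)\otimes\sum_{n\in\mathcal B}c_n\,
    \frac{\kappa-m}{\kappa-k_n}\,\frac{b-l}{b-b_n}\,\Phi_n.
  \end{equation*}
  Each fraction has modulus at most two, and the $\Phi_n$ are orthonormal.
  Therefore
  \begin{equation*}
    \norm{C_{\mathcal B}}_1\le4\,\sup_{\mathbb D}\norm\Gamma\,
    \Bigl(\sum_{n\in\mathcal B}c_n^2\Bigr)^{1/2}.
  \end{equation*}
  On $\mathbb D$ we have $|Z_k(\kappa)|\lesssim(1+|K-m|)^{-6}$, and moreover
  $|k^2-m^2|\lesssim m(1+|K-m|)^2$. Lemma~\ref{lem:amp} and
  \eqref{eq:corr} thus yield
  \begin{equation*}
    \norm{C_{\mathcal B}}_1\lesssim
    w^\gamma\,(1+l)\e^{-\sqrt l/8}\,\frac m{(1+|K-m|)^4}.
  \end{equation*}
  There are at most four blocks for each pair $(m,l)$, and summation over $l$
  and $m$ finishes the proof.
\end{proof}

\begin{proposition}\label{prp:split}
  Let $k\in[K,K+1]$ with $K\ge K_0(w)$, and let $\lambda=k^2$. Every
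  $u\in\mathcal D$ with $-\Delta u=\lambda u$ can be written as $u=u^A+u^B$
  with $u^A,u^B\in\mathcal D$, where $u^A$ is flat on $B$, $u^B$ is flat on
  $A$, and
  \begin{equation*}
    (-\Delta-\lambda)u^A=C_ku,\qquad(-\Delta-\lambda)u^B=-C_ku.
  \end{equation*}
\end{proposition}

\begin{proof}
  We abbreviate $Z_n:=Z_k(k_n)$, $u_n:=(u,\Phi_n)$,
  $\alpha_n:=[u,\Phi_n]_A$ and $\beta_n:=[u,\Phi_n]_B$. By~\eqref{eq:green}
  and~\eqref{eq:flat},
  \begin{equation}\label{eq:ab}
    (\lambda_n-\lambda)u_n=\alpha_n+\beta_n,\qquad
    (u,\Xi_n)=\begin{cases}\alpha_n,&n\in\NA,\\
    \beta_n,&n\in\NB.\end{cases}
  \end{equation}

  First we separate two pieces localised at the windows. The functions $Z_k$
  and $F(\kappa):=(1-Z_k(\kappa))/(\kappa^2-k^2)$ are even, entire of
  exponential type at most $\frac14$, and $\Err(\kappa^{-2})$ on the real
  axis. By the Paley--Wiener theorem, the operators $Z_k(\sqrt{H_E})$ and
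  $F(\sqrt{H_E})$ are superpositions of the wave propagators
  $\cos(t\sqrt{H_E})$ with $|t|\le\frac14$. Hence they enlarge supports by at
  most $\frac14$. They also map $\Lsqr(E)$ boundedly into $\dom H_E$. We can
  thus define $f_A,g_A\in\Lsqr(E)$ by
  \begin{equation*}
    (f_A,\eta):=\bigl[u,F(\sqrt{H_E})\eta\bigr]_A,\qquad
    (g_A,\eta):=\bigl[u,Z_k(\sqrt{H_E})\eta\bigr]_A,\qquad\eta\in\Lsqr(E),
  \end{equation*}
  and both are supported within distance $\frac13$ of $A$. Their Fourier
  coefficients are $F(k_n)\alpha_n$ and $Z_n\alpha_n$. Define $f_B,g_B$ in the
  same way, and let $u_0:=\sum_nZ_nu_n\Phi_n\in\dom H_E$. The first identity
  in~\eqref{eq:ab} gives
  \begin{equation*}
    u=u_0+f_A+f_B,\qquad(H_E-\lambda)u_0=g_A+g_B.
  \end{equation*}
  Thus $f_A+f_B\in\mathcal D$ and $(-\Delta-\lambda)(f_A+f_B)=-g_A-g_B$. The
  supports belonging to $A$ and to $B$ have positive distance, and we
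  conclude that
  \begin{equation*}
    f_A,f_B\in\mathcal D,\qquad
    (-\Delta-\lambda)f_A=-\sum_nZ_n\alpha_n\Phi_n.
  \end{equation*}

  Next we distribute the modes of $u_0$ between the two sides, putting
  \begin{align*}
    u^A&:=f_A+\sum_{n\in\NB}Z_nu_n(\Phi_n-\Psi_n)+\sum_{n\in\NA}Z_nu_n\Psi_n,\\
    u^B&:=f_B+\sum_{n\in\NA}Z_nu_n(\Phi_n-\Psi_n)+\sum_{n\in\NB}Z_nu_n\Psi_n.
  \end{align*}
  The series converge in $\dom H_E$, the sum of the two functions is $u$, and
  the flatness follows from~\eqref{eq:flat}. Finally, by~\eqref{eq:ab},
  \begin{align*}
    (-\Delta-\lambda)u^A
    &=-\sum_nZ_n\alpha_n\Phi_n+\sum_{n\in\NB}Z_n(\alpha_n+\beta_n)\Phi_n
      -\sum_n\epsilon_nZ_nu_n\Xi_n\\
    &=\sum_n\epsilon_nZ_n\bigl((u,\Xi_n)\Phi_n-(u,\Phi_n)\Xi_n\bigr)=C_ku.
  \end{align*}
  The equation for $u^B$ follows by subtraction.
\end{proof}

\subsection{The spectrum of the network}

We can now assemble the valves and prove our main result.

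\begin{theorem}\label{thm:main}
  There is an absolute constant $c$ with the following property. Let $\Omega$
  be a valve network with parameter $w$, let $N$ be as in
  Section~\ref{sec:spaces}, and let $H_\Omega$ be its Dirichlet or Neumann
  Laplacian. Then
  \begin{equation*}
    \bigl|\sigma(H_\Omega)\cap[K^2,(K+1)^2]\bigr|\le cNw^\gamma K
  \end{equation*}
  for all integers $K\ge K_0(w)$, where $\gamma=\frac14$ in the Dirichlet
  case and $\gamma=\frac1{24}$ in the Neumann case. In particular, the
  spectrum has upper density at most $cNw^\gamma$, and it has infinitely many
  gaps if $cNw^\gamma\le1$.
\end{theorem}

\begin{proof}
  Fix $K$. By Proposition~\ref{prp:trace} and
  Lemma~\ref{lem:abs}\,\eqref{abs.ii} there is an operator $T\ge0$ on
  $\Lsqr(E)$ with $\tr T\lesssim w^\gamma K$ such that
  $C_k=T^{1/2}M_kT^{1/2}$, $\norm{M_k}\le1$, for all $k\in[K,K+1]$. Let $T_v$
  be the operator on $\Lsqr(\Omega_v)$ which acts as $T$ on each valve and as
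  zero on the chamber. We apply Lemma~\ref{lem:abs}\,\eqref{abs.i} to $H_v$
  and $T_v$, for one vertex of each type. Let $\Sigma_K$ be the union of
  $\sigma(H_E)$ and the resulting sets. Then
  \begin{equation*}
    |\Sigma_K|\le8N\tr T\lesssim Nw^\gamma K.
  \end{equation*}
  We claim that any $\lambda=k^2\in[K^2,(K+1)^2]\setminus\Sigma_K$ belongs to
  the resolvent set of $H_\Omega$. Let $u\in\dom H_\Omega$ and
  $f:=(H_\Omega-\lambda)u$. In the rest of the proof, the constants in
  $\Err(\cdot)$ may depend on $\lambda$ and on the finitely many types, but
  not on $u$, $v$ or $e$.

  On a valve $E_e$, let $p:=(H_E-\lambda)^{-1}(f|_{E_e})$. We split $u-p$ by
  Proposition~\ref{prp:split} and put
  \begin{equation*}
    u_e^A:=(u-p)^A+\chi p,\qquad u_e^B:=(u-p)^B+(1-\chi)p.
  \end{equation*}
  These functions belong to $\mathcal D$, add up to $u|_{E_e}$, and are flat on
  $B_e$ and $A_e$, respectively. The operator $-\Delta-\lambda$ maps them to
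  $\pm C_k(u|_{E_e})$, up to an error of norm $\Err(\norm{f|_{E_e}})$.

  Define $u_v$ on $\Omega_v$ as follows. It equals $u$ on $X_v$. On an
  adjacent valve it equals $u_e^A$ if $A_e$ opens into $X_v$, and $u_e^B$ if
  $B_e$ does. The difference $u-u_v$ vanishes on $X_v$ and is flat on the
  windows opening into $X_v$, so $u_v\in\Sob^2(\Omega_v)$. Moreover, $u_v$
  satisfies the boundary condition on $\partial\Omega_v$, because it is flat
  on the closed windows. Hence $u_v\in\dom H_v$ and
  \begin{equation}\label{eq:local}
    u_v=(H_v-\lambda)^{-1}
    \bigl(T_v^{1/2}M_vT_v^{1/2}(u|_{\Omega_v})+f_v\bigr),
  \end{equation}
  where $\norm{M_v}\le1$ and $\norm{f_v}=\Err(\norm{f|_{\Omega_v}})$. Since
  $\lambda\notin\Sigma_K$, this implies
  \begin{equation*}
    \norm{T_v^{1/2}u_v}\le\tfrac14\norm{T_v^{1/2}(u|_{\Omega_v})}
    +\Err(\norm{f|_{\Omega_v}}).
  \end{equation*}
  Put $R^2:=\sum_e\norm{T^{1/2}(u|_{E_e})}^2<\infty$. Each valve lies in
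  exactly two of the sets $\Omega_v$, and $u=\sum_vu_v$ if we extend the
  $u_v$ by zero. Consequently,
  \begin{equation*}
    R\le\sqrt2\Bigl(\sum_v\norm{T_v^{1/2}u_v}^2\Bigr)^{1/2}
    \le\tfrac12R+\Err(\norm f),
  \end{equation*}
  so $R=\Err(\norm f)$. Using~\eqref{eq:local} once more we obtain
  $\norm u=\Err(\norm{(H_\Omega-\lambda)u})$, which proves the claim and hence
  the estimate.

  The bound on the density follows by summation over $K$. If
  $cNw^\gamma\le1$, then each of the intervals $[K^2,(K+1)^2]$,
  $K\ge K_0(w)$, meets the resolvent set. As the spectrum is unbounded from
  above, there are infinitely many gaps.
\end{proof}

\begin{remark}
  Neither $c$ nor $K_0(w)$ depends on the chambers. The sets $\Sigma_K$
  depend only on the list of types, and not on the way they are assembled.
  For example, networks built from one stock of pieces over arbitrary
  connected subgraphs of the square lattice have infinitely many gaps in
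  common, once $w$ is small enough.
\end{remark}

\begin{remark}
  We make no claim that the exponents are optimal, and the proof does not
  give density zero for a fixed $w$. The construction is two-dimensional: two
  coplanar windows in $\R^3$ are joined by a whole family of grazing rays.
  Euclidean waveguides of higher dimension, as well as smooth periodic
  metrics on the whole plane, are not covered.
\end{remark}

%----------------------------------------------------------------------
\section{Examples}
\label{sec:ex}
%----------------------------------------------------------------------

\subsection{Periodic waveguides and perforated planes}

To make the valve part of a smooth channel, we attach a tube below $A$,
another one below the right component of $B$, and a small closed pocket below
the left component of $B$. Their walls are chosen to continue the elliptic
arc smoothly at the two corners, and to leave the base with contact of
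infinite order at the other endpoints of the windows. The result is a smooth
simply connected channel with two ends. The pocket is counted as part of the
chamber into which $B$ opens.

\begin{corollary}\label{cor:per}
  For every $\eta\in(0,1)$ there are
  \begin{enumerate}
  \item a simply connected $\Z$-periodic domain with $\mathsf C^\infty$
    boundary, contained in a strip, and
  \item a connected $\Z^2$-periodic domain whose complement consists of the
    disjoint lattice translates of one closed Jordan domain with
    $\mathsf C^\infty$ boundary,
  \end{enumerate}
  such that in each case the union of the Dirichlet and Neumann spectra has
  upper density less than $\eta$. In particular, the two Laplacians have
  infinitely many gaps in common.
\end{corollary}

\begin{proof}
  For the first domain, take the valves $E+4j$, $j\in\Z$, and join the right
  component of each window $B$ to the next window $A$ by a tube in the lower
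  half-plane, as in Figure~\ref{fig:guide}. There is one type of vertex, and
  $N=2$. For the second, take a smooth periodic neighbourhood of a square
  lattice graph with long edges, and replace a portion of each edge, in a
  periodic way, by the channel described above. Again there is one type, and
  $N=4$. In both cases $N$ does not depend on $w$, so it remains to take $w$
  small and to apply Theorem~\ref{thm:main} to each boundary condition.
\end{proof}

The second domain is the cross-section of a photonic crystal made of
perfectly conducting rods. For waves propagating in the transverse plane, the
two polarisations are described by the Dirichlet and Neumann Laplacians. Such
a crystal can therefore have infinitely many gaps common to both
polarisations.

\subsection{Thin networks and vertex couplings}

Consider a periodic planar graph with straight edges and finitely many edges
per period, and fix $w$ with $cNw^{1/24}\le1$, where $N$ is bounded by twice
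that number of edges. Build a fat graph of width $\varepsilon$ over it, and
place in the middle of each edge a copy of the above channel scaled by
$\varepsilon$. After magnification by $1/\varepsilon$ this is a valve
network, with $w$ and the bound on $N$ independent of $\varepsilon$. The upper
density is invariant under scaling, so \emph{every} member of the family has
infinitely many gaps.

On the other hand, the inserted channels are simply neighbourhoods of
vertices of degree two. By \cite{KZ01,Po06}, the Neumann Laplacians converge
to the Kirchhoff Laplacian as $\varepsilon\to0$. If the graph is a line, the
limit has no gaps at all. The limiting vertex coupling of \cite{EP13} thus
does not determine the high-energy behaviour of a network. Gaps which
dominate the bands, known on graphs from $\delta'$ couplings, can be produced
at a fixed width by the shape of the junctions alone.

\subsection{Manifolds without boundary}

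The double of the first domain in Corollary~\ref{cor:per} is a periodic
cylinder whose spectrum is the union of the Dirichlet and Neumann spectra.
Its metric is only Lipschitz along the seam. In higher dimensions one can
obtain analytic examples by a different mechanism, which confines all
transverse modes but one. It rests on the separation of variables for
$\mathit{Sol}$-manifolds \cite{BDV06}, and complements the finite numbers of
gaps obtained in \cite{Po03,ST16}.

\begin{proposition}
  In every dimension $d+1\ge3$ there is a closed real-analytic Riemannian
  manifold with a $\Z$-covering whose Laplacian has infinitely many gaps.
\end{proposition}

\begin{proof}
  Let $P\in\mathrm{SL}(d,\Z)$ be symmetric and positive definite, without the
  eigenvalue one. We may take a direct sum of matrices
  $(\min\{i,j\})_{i,j}$ of sizes two and three. Let $\varrho>0$ be the
  $1$-periodic ground state of $-\partial_x^2+\cos2\pi x$, with eigenvalue
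  $e_0$, and put $r:=\varrho^{2/d}$. The metric
  $\mathrm dx^2+r(x)^2|P^x\,\mathrm dy|^2$ on $\R\times\R^d/\Z^d$ is invariant
  under $(x,y)\mapsto(x+1,P^{-1}y)$, and the quotient is compact. Expanding
  into Fourier series in $y$ and multiplying by $\varrho$, we transform the
  Laplacian into the orthogonal sum of the operators
  \begin{equation*}
    h_\xi=h_0+4\pi^2r^{-2}|P^{-x}\xi|^2,\qquad
    h_0=-\partial_x^2+\cos2\pi x-e_0\ge0,\qquad\xi\in\Z^d,
  \end{equation*}
  on $\Lsqr(\R)$. All gaps of the Mathieu operator $h_0$ are open
  \cite[Sec.~XIII.16]{RS78}.

  If $\xi\ne0$, then $|P^{-x}\xi|\ge1$ for integer $x$. Hence $\xi$ has
  nonzero components in both the expanding and the contracting subspace of
  $P$. The potential of $h_\xi$ therefore tends to infinity at both ends, and
  its spectrum is discrete. Furthermore, $h_\xi$ and $h_{P\xi}$ are unitarily
  equivalent by a translation. If $h_\xi$ has spectrum below $\Lambda$, then
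  $4\pi^2r^{-2}|P^{-x}\xi|^2\le\Lambda$ for some $x$. Replacing $\xi$ by a
  suitable $P^j\xi$ we may assume $x\in[0,1]$, which leaves finitely many
  possibilities for $\xi$. The spectrum of the covering is thus the union of
  $\sigma(h_0)$ and a locally finite set.
\end{proof}

\begin{thebibliography}{BDV06}

\bibitem[AEL94]{AEL94} J.~E. Avron, P.~Exner, and Y.~Last, \emph{Periodic
Schr\"odinger operators with large gaps and Wannier--Stark ladders}, Phys.
Rev. Lett. \textbf{72} (1994), 896--899.

\bibitem[BB13]{BB13} R.~Band and G.~Berkolaiko, \emph{Universality of the
momentum band density of periodic networks}, Phys. Rev. Lett. \textbf{111}
(2013), 130404.

\bibitem[BDV06]{BDV06} A.~V. Bolsinov, H.~R. Dullin, and A.~P. Veselov,
\emph{Spectra of Sol-manifolds: arithmetic and quantum monodromy}, Comm.
Math. Phys. \textbf{264} (2006), 583--611.

\bibitem[Bo19]{Bo19} D.~I. Borisov, \emph{Bethe--Sommerfeld conjecture for
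periodic Schr\"odinger operators in strip}, J. Math. Anal. Appl.
\textbf{479} (2019), 260--282.

\bibitem[BEG03]{BEG03} J.~Br\"uning, P.~Exner, and V.~A. Geyler, \emph{Large
gaps in point-coupled periodic systems of manifolds}, J. Phys. A \textbf{36}
(2003), 4875--4890.

\bibitem[CGT82]{CGT82} J.~Cheeger, M.~Gromov, and M.~Taylor, \emph{Finite
propagation speed, kernel estimates for functions of the Laplace operator,
and the geometry of complete Riemannian manifolds}, J. Differential Geom.
\textbf{17} (1982), 15--53.

\bibitem[CW26]{CW26} K.~Cherednichenko and C.~Wu, \emph{Norm-resolvent
asymptotics for the Neumann Laplacian on periodic resonant thin structures},
arXiv:2610.17294.

\bibitem[EP05]{EP05} P.~Exner and O.~Post, \emph{Convergence of spectra of
graph-like thin manifolds}, J. Geom. Phys. \textbf{54} (2005), 77--115.

\bibitem[EP13]{EP13} P.~Exner and O.~Post, \emph{A general approximation of
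quantum graph vertex couplings by scaled Schr\"odinger operators on thin
branched manifolds}, Comm. Math. Phys. \textbf{322} (2013), 207--227,
arXiv:1205.5129.

\bibitem[ET17]{ET17} P.~Exner and O.~Turek, \emph{Periodic quantum graphs
from the Bethe--Sommerfeld perspective}, J. Phys. A \textbf{50} (2017),
455201.

\bibitem[FS08]{FS08} L.~Friedlander and M.~Solomyak, \emph{On the spectrum of
narrow periodic waveguides}, Russ. J. Math. Phys. \textbf{15} (2008),
238--242.

\bibitem[Gr08]{Gr08} D.~Grieser, \emph{Spectra of graph neighborhoods and
scattering}, Proc. Lond. Math. Soc. \textbf{97} (2008), 718--752.

\bibitem[Gri85]{Gri85} P.~Grisvard, \emph{Elliptic problems in nonsmooth
domains}, Pitman, Boston, 1985.

\bibitem[Kh14]{Kh14} A.~Khrabustovskyi, \emph{Opening up and control of
spectral gaps of the Laplacian in periodic domains}, J. Math. Phys.
\textbf{55} (2014), 121502.

\bibitem[Ku16]{Ku16} P.~Kuchment, \emph{An overview of periodic elliptic
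operators}, Bull. Amer. Math. Soc. \textbf{53} (2016), 343--414.

\bibitem[KZ01]{KZ01} P.~Kuchment and H.~Zeng, \emph{Convergence of spectra of
mesoscopic systems collapsing onto a graph}, J. Math. Anal. Appl.
\textbf{258} (2001), 671--700.

\bibitem[Me95]{Me95} R.~B. Melrose, \emph{Geometric scattering theory},
Cambridge University Press, 1995.

\bibitem[MV07]{MV07} S.~Molchanov and B.~Vainberg, \emph{Scattering solutions
in networks of thin fibers: small diameter asymptotics}, Comm. Math. Phys.
\textbf{273} (2007), 533--559.

\bibitem[Na10]{Na10} S.~A. Nazarov, \emph{An example of multiple gaps in the
spectrum of a periodic waveguide}, Sb. Math. \textbf{201} (2010), 569--594.

\bibitem[Pa08]{Pa08} L.~Parnovski, \emph{Bethe--Sommerfeld conjecture}, Ann.
Henri Poincar\'e \textbf{9} (2008), 457--508.

\bibitem[PS10]{PS10} L.~Parnovski and A.~V. Sobolev, \emph{Bethe--Sommerfeld
conjecture for periodic operators with strong perturbations}, Invent. Math.
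\textbf{181} (2010), 467--540.

\bibitem[PP58]{PP58} L.~Penrose and R.~Penrose, \emph{Puzzles for Christmas},
New Scientist, 25 December 1958.

\bibitem[Po03]{Po03} O.~Post, \emph{Periodic manifolds with spectral gaps},
J. Differential Equations \textbf{187} (2003), 23--45.

\bibitem[Po06]{Po06} O.~Post, \emph{Spectral convergence of
quasi-one-dimensional spaces}, Ann. Henri Poincar\'e \textbf{7} (2006),
933--973.

\bibitem[Ra78]{Ra78} J.~Rauch, \emph{Illumination of bounded domains}, Amer.
Math. Monthly \textbf{85} (1978), 359--361.

\bibitem[RS78]{RS78} M.~Reed and B.~Simon, \emph{Methods of modern
mathematical physics IV: Analysis of operators}, Academic Press, New York,
1978.

\bibitem[ST16]{ST16} R.~Schoen and H.~Tran, \emph{Complete manifolds with
bounded curvature and spectral gaps}, J. Differential Equations \textbf{261}
(2016), 2584--2606.

\bibitem[Yo98]{Yo98} K.~Yoshitomi, \emph{Band gap of the spectrum in
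periodically curved quantum waveguides}, J. Differential Equations
\textbf{142} (1998), 123--166.

\end{thebibliography}

\end{document}
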